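\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}\newcommand{\N}{\mathcal N}
\newcommand{\PP}{\mathcal P}\newcommand{\GG}{\mathcal G}\newcommand{\HH}{\mathcal H}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{abstract}
Let $\N$ be the number of lattice points on the circle $x^2+y^2=n$. We prove that the corresponding Laplace eigenfunctions on the standard torus satisfy $\|f\|_q\ll_{q,\epsilon}\N^\epsilon\|f\|_2$ for every finite $q$. This is Bourgain's conjecture up to an arbitrarily small power of the multiplicity, and was known for $q\le 6$. We deduce that the number of $2k$-tuples of these lattice points with sum zero is $(2k-1)!!\,\N^k$ up to a power saving error, for every $k$ and with no exceptional energies.
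\end{abstract}

\title[Spectral correlations of all orders]{Spectral correlations of all orders for toral eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper concerns the size of Laplace eigenfunctions on $\T=\R^2/\Z^2$, and the additive relations among their frequencies. For a sum of two squares $n\ge1$ put
\[
\Lambda_n=\{\lambda\in\Z^2:\|\lambda\|^2=n\},\qquad \N=\N_n=|\Lambda_n|.
\]
With $e(x)=\exp(2\pi ix)$, the eigenfunctions of eigenvalue $4\pi^2n$ are the sums
\begin{equation}\label{eq:f}
f(x)=\sum_{\lambda\in\Lambda_n}a_\lambda e(\ip\lambda x).
\end{equation}

\subsection{Spectral correlations}
Gaussian coefficients in \eqref{eq:f} give the arithmetic random wave, whose covariance function is $r_n(x)=\N^{-1}\sum_\lambda e(\ip\lambda x)$. The moments of $r_n$ count additive relations:
\[
\int_\T r_n^{2k}\,dx=\frac{|S_{2k}(n)|}{\N^{2k}},\qquad
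S_{2k}(n)=\Big\{(\lambda_1,\dots,\lambda_{2k})\in\Lambda_n^{2k}:\sum_j\lambda_j=0\Big\}.
\]
Tuples made of antipodal pairs contribute $(2k-1)!!\,\N^k+O_k(\N^{k-1})$, and the problem is to bound the others. As $\N=n^{o(1)}$, an estimate that loses $n^\epsilon$ says nothing here.

\subsection{Prior work on this problem}
The nodal length variance asymptotics of Krishnapur, Kurlberg and Wigman \cite{KKW} rest on Bourgain's estimate $|S_6(n)|=o(\N^4)$. They conjectured $|S_6(n)|\ll\N^{3+\epsilon}$. Bombieri and Bourgain \cite{BB} obtained the exponent $7/2$, and the antipodal tuples are known to dominate for every $k$ along a density one set of $n$ \cite{BB,B14}. For general coefficients, Cooke \cite{Co} and Zygmund \cite{Zy} proved $\|f\|_4\ll\|f\|_2$, and Bourgain \cite{B13} conjectured that $\|f\|_q\ll_q\|f\|_2$ for every finite $q$.

Cushman, Demeter and Wu \cite{CDW} recently proved the conjecture of \cite{KKW}, and Li and Yung \cite{LY} showed that $\|f\|_6\ll(\log\N)^{1/6}\|f\|_2$. Xie and Zhang \cite{XZ} then established Bourgain's conjecture for $q<6$, together with
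\[
|S_6(n)|\ll\N^3,\qquad |S_{2k}(n)|\ll\N^{2k-3-\delta}\quad(k\ge4)
\]
for an absolute $\delta>0$. For general eigenfunctions and $q>6$ these results lose a factor $\N^{1/2-3/q}$, a loss that is unavoidable on the parabola.

\subsection{Our results}

\begin{theorem}\label{thm:Lq}
For every $q<\infty$ and $\epsilon>0$, every eigenfunction \eqref{eq:f} satisfies
\[
\|f\|_q\ll_{q,\epsilon}\N_n^\epsilon\,\|f\|_2 .
\]
\end{theorem}

For equal coefficients the factor $\N^\epsilon$ can be removed.

\begin{theorem}\label{thm:corr}
For every $k\ge2$ there is $\delta>0$ such that, for all $n$,
\[
|S_{2k}(n)|=(2k-1)!!\,\N_n^k+O_k\big(\N_n^{k-\delta}\big).
\]
\end{theorem}

The proofs use compactness and give no explicit constants. We do not remove the factor $\N^\epsilon$ for general coefficients.

\subsection{Background and method}
Convexity alone cannot give these theorems. The $N$-point subsets of the unit circle used in the disproof of the unit distance conjecture \cite{UD}, which lie in number fields of large degree, have only $N^{O(\log k)}$ distinct $k$-fold sums.

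We first show that a counterexample to Theorem~\ref{thm:Lq} contains a large set of frequencies occupying boundedly many residue classes modulo every fixed power of every relevant prime. This combines a $p$-adic form of the bilinear step in decoupling (cf.\ \cite{BD,XZ}) with a tail estimate for extremizers in the manner of \cite{HL}.

The main work is to show that no such set exists, which is beyond the larger sieve \cite{Ga}. Heuristically, the set would be a large family of units on an arithmetic surface of small height. The Hodge index theorem would then produce a graph whose second eigenvalue has very high multiplicity, contrary to the theorem of Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ}. This picture motivated the proof but is not used in it. The deep inputs are the weak polynomial Freiman--Ruzsa theorem \cite{GGMT} and a bound for the covering radius of stable lattices \cite{RS,KL}.

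\subsection{Outline of the paper}
Section~\ref{sec:main} deduces Theorem~\ref{thm:Lq} from two preparatory results, which are proved in Sections~\ref{sec:extr} and~\ref{sec:sieve}. The second relies on two constructions, postponed to Sections~\ref{sec:lattice} and~\ref{sec:char}. Section~\ref{sec:corr} proves Theorem~\ref{thm:corr}. We write $H$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information.

\section{Proof of Theorem \ref{thm:Lq}}\label{sec:main}

\subsection{Classes of Gaussian integers}
Identify $\Z^2$ with $\Z[i]$. For each split prime $p\equiv1\pmod4$ fix a factorization $p=\varpi\bar\varpi$, put $z_p=\varpi/\bar\varpi$, and embed $\Q(i)$ in $\Q_p$ by completing at $\varpi$. Let $\ord_p$ be the valuation. For $a\ge1$, the \emph{class of order $a$} at $p$ of a nonzero number is its image in $\Q_p^\times/(1+p^a\Z_p)$. Its class of order $0$ is its valuation. If two numbers of equal complex modulus have the same class, then so do their conjugates.

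For a set $\PP$ of split primes and $v\in\Z^\PP$ write $z^v=\prod_pz_p^{v_p}$.

\begin{definition}
A set $A\subseteq\{0,\dots,L\}^\PP$ is \emph{$L$-concentrated} if, for all $p\in\PP$ and $a\ge1$, the numbers $z^v$ with $v\in A$ occupy at most $\exp(La^L)$ classes of order $a$ at $p$.
\end{definition}

\subsection{The preparatory results}
Let $K_q(n)$ be the maximum of $\|f\|_q/\|f\|_2$ over \eqref{eq:f}.

\begin{proposition}\label{prop:extr}
Let $q\ge4$ be even, $0<\gamma<1/2$ and $L\ge1$. There is $L'$ with the following property. Suppose that $n$ is a product of split primes with exponents at most $L$, that $\N\ge L'$, and that $K_q(n)\ge\N^{2\gamma}$. Then for some set $\PP$ of prime factors of $n$ there is an $L'$-concentrated set $A\subseteq\Z^\PP$ with $|A|\ge\N^\gamma$.
\end{proposition}

\begin{theorem}\label{thm:sieve}
Let $L\ge1$ and $c>0$. If $r=|\PP|$ is sufficiently large in terms of $L$ and $c$, then every $L$-concentrated set $A\subseteq\Z^\PP$ satisfies $|A|<e^{cr}$.
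\end{theorem}

\subsection{Proof of Theorem \ref{thm:Lq} assuming the preparatory results}
We may take $q\ge4$ even. Multiplication by a Gaussian integer preserves additive relations, so we may assume that all prime factors of $n$ are split. Then $\N=4\prod_{p^e\|n}(e+1)$.

We remove large exponents by an argument of Chang \cite{Ch}. In computing $K_q(n)$ we may assume $a_\lambda\ge0$. Let $p^e\|n$, and write $f=\sum_\nu f_\nu$ according to the value of $\ord_p\lambda$. In a vanishing sum the least valuation occurs twice, so by H\"older's inequality
\[
\|f\|_q^q\le\binom q2\sum_\nu\|f_\nu\|_q^2\,\|f\|_q^{q-2}.
\]
The spectrum of $f_\nu$ lies in a multiple of $\Lambda_{n/p^e}$, and hence $K_q(n)\le qK_q(n/p^e)$. Removing all primes with $e>L$ costs at most $q^{\log\N/\log L}\le\N^\gamma$ if $L=L(q,\gamma)$ is large.

Now let all exponents be at most $L$, and suppose that $K_q(n)\ge\N^{2\gamma}$ with $\N$ arbitrarily large. Proposition~\ref{prop:extr} gives concentrated sets with $(L'+1)^r\ge|A|\ge\N^\gamma\ge2^{\gamma r}$. This contradicts Theorem~\ref{thm:sieve}. Therefore $K_q(n)\ll\N^{3\gamma}$ for all $n$. \qed

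\section{Proof of Proposition \ref{prop:extr}}\label{sec:extr}

Constants in this section depend on $q,\gamma,L$.

\subsection{An extremal eigenfunction}
Define $s$ by $1/s=1/2+\gamma$. Choose $f$ maximizing $\|f\|_q$ subject to $\sum|a_\lambda|^s=1$. The maximum $K$ is at least $\N^\gamma$. For $B\subseteq\Lambda_n$ put
\[
\mu(B)=\sum_{\lambda\in B}|a_\lambda|^s,\qquad g_B(x)=K^{-1}\sum_{\lambda\in B}a_\lambda e(\ip\lambda x),\qquad g=g_{\Lambda_n}.
\]
Then $\|g\|_q=1$ and $\|g_B\|_q\le\mu(B)^{1/s}$. Multiplying the coefficients in $B$ by $1+t$ and differentiating at $t=0$ gives $\mu(B)=\Re\int|g|^{q-2}\bar g\,g_B$. For a single point this yields $\mu(\lambda)\le\mu(\lambda)^{1/2}/K$, so
\begin{equation}\label{eq:atom}
\mu(\lambda)\le\N^{-2\gamma}.
\end{equation}
Next let $B\subseteq B'$ and $B''=\Lambda_n\setminus B'$. We have
$|g|^{q-1}\le|g_{B'}|^{q-1}+|g_{B''}|\sum_{j=0}^{q-2}|g|^j|g_{B'}|^{q-2-j}$.
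Since $q/s\ge2$, H\"older's inequality gives
\begin{equation}\label{eq:EL}
\mu(B)\le\mu(B')^2+q\,\|g_Bg_{B''}\|_{q/2}.
\end{equation}

\subsection{Heavy and light classes}
Fix $p\mid n$, and regard classes at $p$ as subsets of $\Lambda_n$.

\begin{lemma}\label{lem:bil}
Let $C$ be a class of order $a\ge0$. Then $\|g_Bg_C\|_{q/2}\le\delta^{2\gamma/q}$, for $0<\delta\le1$, in each of the following cases:
\begin{enumerate}[(i)]
\item $B$ is a union of classes of order $a$, each of mass at most $\delta$;
\item $B$ is a union of classes of order $2a+1$, each of mass at most $\delta$ and of valuation different from that of $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\lambda_0\in C$. Let $\mathcal L$ be the group of $\xi\in\Z[i]$ for which $\xi/\lambda_0$ and $\bar\xi/\bar\lambda_0$ lie in $p^a\Z_p$ and their sum lies in $p^{2a}\Z_p$. If $\lambda=\lambda_0u\in\Lambda_n$, then $\bar\lambda=\bar\lambda_0/u$. As $u+1/u-2=(u-1)^2/u$, we have $C\subseteq\lambda_0+\mathcal L$.

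If two points $\lambda_0u$ and $\lambda_0u'$ of $\Lambda_n$ are congruent modulo $\mathcal L$, then
\[
u-u',\ \ \frac1u-\frac1{u'}\in p^a\Z_p,\qquad (u-u')\Big(1-\frac1{uu'}\Big)\in p^{2a}\Z_p.
\]
When $\ord_pu<0$ this forces $\ord_pu'=\ord_pu$, and then $u'/u\in1+p^{2a+1}\Z_p$. The case $\ord_pu>0$ follows by inversion. In the remaining case $u$ and $u'$ are units with the same class of order $a$. Thus every coset of $\mathcal L$ meets $B$ in a set $B_j$ of mass at most $\delta$.

The spectrum of $|g_C|^{q-2}$ lies in $\mathcal L$, so
\[
\int|g_B|^2|g_C|^{q-2}=\sum_j\int|g_{B_j}|^2|g_C|^{q-2}\le\sum_j\mu(B_j)^{1+2\gamma}\le\delta^{2\gamma}.
\]
Finally, $|g_Bg_C|^{q/2}=(|g_B|^2|g_C|^{q-2})^\theta(|g_B|^q)^{1-\theta}$ with $\theta=q/(2q-4)\in[\frac12,1]$. Apply H\"older's inequality.
\end{proof}

Let $\Lambda^\nu$ be the set of points of valuation $\nu$. Fix a small $\sigma>0$, and call $p$ \emph{active} if $\sum_\nu\mu(\Lambda^\nu)^2\le1-\sigma$. We choose $\sigma$ so that at an inactive prime the valuation has entropy at most $\gamma/10$ under $\mu$. Let $e^{-h_a(\lambda)}$ be the mass of the class of order $a$ containing $\lambda$.

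\begin{lemma}\label{lem:tail}
At an active prime, $\int h_a^2\,d\mu\le C_1a^{C_1}$ for all $a\ge1$.
\end{lemma}

\begin{proof}
Put $B_a(t)=\{h_a>t\}$, $\beta_a(t)=\mu(B_a(t))$ and $D=q/\gamma$. The complement of $B_a(t)$ consists of at most $e^t$ classes. Apply \eqref{eq:EL} with $B=B_a(Dt)$ and $B'=B_a(t)$, and use Lemma~\ref{lem:bil}(i) for each of these classes. This gives
\begin{equation}\label{eq:sq}
\beta_a(Dt)\le\beta_a(t)^2+qe^{-t}.
\end{equation}
Now take $B=B_{2a+1}(Dt)\cap\Lambda^\nu$ and $B'=B_a(t)\cup\Lambda^\nu$, use Lemma~\ref{lem:bil}(ii), and sum over $\nu$:
\begin{equation}\label{eq:seed}
\beta_{2a+1}(Dt)\le1-\sigma+(L+3)\beta_a(t)+(L+1)qe^{-t}.
\end{equation}
Set $b_a(t)=\beta_a(t)+2\sqrt q\,e^{-t/2}$. By \eqref{eq:sq}, $b_a(Dt)\le b_a(t)^2$. By \eqref{eq:seed}, there is a constant $b_*\in(0,\frac12)$ such that $b_a(t)\le b_*$ implies $b_{2a+1}(Dt)\le1-\sigma/2$. After boundedly many squarings, it also implies $b_{2a+1}(Ct)\le b_*$.

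Since $\beta_0(t)\le(L+1)e^{-t}$ and $\beta_a$ increases with $a$, induction gives $b_a(t_a)\le b_*$ for some $t_a\ll a^{O(1)}$. Hence $\beta_a(D^jt_a)\le2^{-2^j}$ for all $j\ge0$, which proves the lemma.
\end{proof}

\subsection{Extracting a concentrated set}
Let $\PP$ be the set of active primes, and let $T$ be a large constant. Draw $\lambda$ according to $\mu$. For $p\in\PP$ and $a\ge1$ let $Z_{p,a}$ be the class of order $a$ of $\lambda$ if $h_a(\lambda)>Ta^{C_1+2}$, and a blank symbol otherwise. By Lemma~\ref{lem:tail}, $H(Z_{p,a})\le2C_1/(Ta^2)$, and so $\sum_aH(Z_{p,a})\le\gamma/10$.

Let $Z$ record all the $Z_{p,a}$, the valuations at inactive primes, and the unit in the factorization of $\lambda$. There are at most $\log_2\N$ primes, so $H(Z)\le\gamma\log\N$. Some level set of $Z$ therefore has mass at least $\N^{-\gamma}$, and by \eqref{eq:atom} it has at least $\N^\gamma$ points. It is a constant multiple of a set $\{z^v:v\in A\}$ with $A\subseteq\{0,\dots,L\}^\PP$, and it meets at most $\exp(Ta^{C_1+2})$ classes of order $a$ at each $p\in\PP$. \qed

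\section{Proof of Theorem \ref{thm:sieve}}\label{sec:sieve}

In Sections \ref{sec:sieve}--\ref{sec:char} we fix $L$ and $c$, and assume that there is a sequence of counterexamples $(\PP,A)$ with $r\to\infty$. Implied constants may depend on $L$ and $c$. Fix a nonprincipal ultrafilter on the sequence. The words \emph{almost always} and \emph{limit} refer to this ultrafilter.

\subsection{A lattice of monomials}
We first replace $A$ by a lattice in which real vectors can be rounded with bounded error.

\begin{proposition}\label{prop:lattice}
After replacing $\PP$ by a subset of size $\gg r$, whose size we again call $r$, there exist a lattice $\Gamma$ in a Euclidean space $\Gamma_\R$, homomorphisms
\[
v=(v_p):\Gamma\to\Z^\PP,\qquad \phi_{p,a}:\Gamma\to G_{p,a}\quad(p\in\PP,\ 1\le a\le r),
\]
and a random element $U\in\Gamma$ with the following properties. We write $z^u=z^{v(u)}$ and $\mathring U=U-\E U$.
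\begin{enumerate}[(1)]
\item $G_{p,a}=\Z^d/R$, where $(d,R)$ is one of $O_a(1)$ possible pairs. The class of order $a$ of $z^u$ at $p$ is the image of $\phi_{p,a}(u)$ under a homomorphism taking the basis vectors to classes with valuation in $[0,L]$.
\item Give $G_{p,a}\otimes\R$ the quotient Euclidean norm, and put
$|x|_p^2=v_p(x)^2+\sum_a2^{-a}|\phi_{p,a}(x)|^2$. Then $\sum_p|x|_p^2\ll|x|^2$ for $x\in\Gamma_\R$.
\item $U$ is determined by $v(U)$, and $H(U)\ge r$. We have $|v_p(U)|\ll1$, $|\phi_{p,a}(U)|\ll1$ and $\var v_p(U)\gg1$. For every $a\ge1$, the number $z^U$ has at most $\exp(O(a^L))$ possible classes of order $a$ at $p$.
\item For $x\in\Gamma_\R$ and every orthogonal projection $P$,
\[
\E e^{\ip x{\mathring U}}\le e^{|x|^2},\qquad \E e^{-\pi|P\mathring U|^2}\le e^{-c_1\rk P},\qquad\text{where } c_1\gg1.
\]
\item $\Gamma$ has a fundamental domain $\mathcal V$ whose uniform random point $y$ satisfies $\E e^{c_1|\ip xy|}\le2$ for all unit vectors $x$.
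\end{enumerate}
\end{proposition}

The first bound in (4) and the variational formula for relative entropy give $\E|\E(\mathring U\mid Y)|^2\le4I(U;Y)$ for any random variable $Y$. By (2),
\begin{equation}\label{eq:info}
\sum_p\E\big|\E(v_p(\mathring U)\mid Y)\big|^2\ll I(U;Y).
\end{equation}
Taking $Y=v_J(U):=(v_p(U))_{p\in J}$, we obtain $c_0\gg1$ with
\begin{equation}\label{eq:dense}
H(v_J(U))\ge c_0|J|\qquad(J\subseteq\PP).
\end{equation}
By Fano's inequality we can fix $\epsilon\gg1$ so that, for any coupling $(U,U')$ of two copies of $U$,
\begin{equation}\label{eq:fano}
H(v_p(U)\mid v_p(U'))\ge c_0/4\quad\Longrightarrow\quad\Prob(v_p(U)\ne v_p(U'))\ge4\epsilon .
\end{equation}

All our upper bounds for the entropy of a sum come from the product formula. Let $\omega$ be the probability measure on $\PP$ with $\omega_p$ proportional to $\log p$.

\begin{lemma}\label{lem:deg}
Let $F$ be a signed sum of at most $\prod_{p\in\PP}p$ monomials $z^u$. Suppose that $\ord_pF$ and $\ord_p\bar F$ are at least $-h_p$ for all $p\in\PP$, where $h_p\ge0$, and that $\ord_pF\ge a$ for $p\in J$. If $a\,\omega(J)>2+2\sum_p\omega_ph_p$, then $F=0$.
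\end{lemma}

\begin{proof}
Otherwise $\sum_p(\ord_pF+\ord_p\bar F)\log p=2\log|F|\le2\sum_p\log p$.
\end{proof}

\subsection{Analytic families of characters}
Call a random $X\in\Gamma$ \emph{$B$-tame} if $\E\ip xX^2\le B|x|^2$ for all $x\in\Gamma_\R$. A \emph{$B$-relation} is an almost sure identity $\sum_s\pm z^{X_s}=0$, with fixed signs and at most $B$ terms, in which every $X_s$ is $B$-tame. We extend $\ip\cdot\cdot$ bilinearly to $\Gamma_\C$.

The next proposition gives characters of $\Gamma$ that depend on a complex parameter and nearly respect all such relations.

\begin{proposition}\label{prop:char}
There are $\delta,\Theta>0$ such that for every $B$, almost always, at least $\delta r$ primes $p\in\PP$ have the following property. There exist $w_1,w_2\in\Gamma_\R$, a unitary character $\psi$ of $\Gamma$, and a holomorphic map $\ell:\{|\zeta|<3\}\to\Gamma_\C$ with $|\ell|\le\Theta$, such that, writing $\chi_\zeta(u)=\psi(u)e^{\ip{\ell(\zeta)}u}$:
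\begin{enumerate}[(a)]
\item $|\ip{w_j}x|\le\Theta|x|_p$ for all $x$, the function $\ip{\ell(\zeta)}{w_1}-\zeta$ is a purely imaginary constant, and $\Re\ip{\ell(\zeta)}{w_2}\ge1$.
\item For any coupling $(U,U')$, outside an event of probability $\epsilon$, the inequality $v_p(U')>v_p(U)$ implies $\sup_{|\zeta|\le2}|\chi_\zeta(U'-U)|\le\frac12$.
\item Every $B$-relation satisfies $\sup_{|\zeta|\le2}|\sum_s\pm\chi_\zeta(X_s)|\le1/B$ outside an event of probability $1/B$.
\end{enumerate}
\end{proposition}

We assume both propositions for the rest of this section. We shall build a sum of monomials whose entropy is so small that it must take the same value twice in a certain way, and then rule out this coincidence using $\chi_\zeta$.

\subsection{The random sum}
Choose integers $\Delta,b,b',T,M_1,M_2,B$ in this order, each large in terms of $L,c,\delta,\Theta$ and the earlier ones. Put $a=20b$. Then take a member of the sequence with $r$ large for which Proposition~\ref{prop:char} holds. Let $\GG$ be the set of primes that it supplies, with vectors $w_{p,1},w_{p,2}$. By (a) and (2),
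\begin{equation}\label{eq:bessel}
\sum_{p\in\GG}\sum_{j=1}^2\ip{w_{p,j}}x^2\ll\Theta^2|x|^2.
\end{equation}

Let $M\in[M_1,M_2]$ be a power of two, and put
\[
\eta=M^{-4},\qquad S=\lceil TM^2\log M\rceil.
\]
For $1\le k\le S$ and $p\in\GG$ let $\sigma_{k,p}\in\{0,\pm1\}$ be independent, each nonzero value having probability $\eta$. Our terms are indexed by triples $s=(k,\alpha,\beta)$ with $\alpha,\beta\in\Delta\Z\cap[M,2M]$, ordered so that $\beta$ is nonincreasing. Their number $m$ satisfies
\begin{equation}\label{eq:m}
\frac{T\log M}{4\Delta^2\eta}\le m<M^5 .
\end{equation}
Define
\[
W_{k,j}=\sum_{p\in\GG}\sigma_{k,p}w_{p,j},\qquad x_s=\alpha W_{k,1}+\beta W_{k,2}.
\]
Take $y$ uniform in $\mathcal V$ and independent of $\sigma$, and write
\[
x_s+y=u_s+e_s,\qquad u_s\in\Gamma,\quad e_s\in\mathcal V.
\]
Each $e_s$ is uniform in $\mathcal V$ and independent of $\sigma$. Let $U_s$ be independent copies of $U$, independent of $(\sigma,y)$, and put
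\[
F=\sum_sz^{U_s+u_s},\qquad F_s=\sum_{s'\ge s}z^{U_{s'}+u_{s'}}.
\]
Entropies below are computed with $(\sigma,y)$ held fixed.

\begin{lemma}\label{lem:poles}
Let $h_p=\max_s|v_p(x_s+y)|$ and $h_p'=\max_s|\phi_{p,a}(x_s+y)|$. One can choose $M$ so that $\E\sum_p\omega_ph_p=O(1)$ and $\E\sum_p\omega_ph_p'=O_a(1)$.
\end{lemma}

\begin{proof}
Let $|\xi|=O_a(1)$, and put $t_{p,j}=\ip\xi{w_{p,j}}$ and
\[
g_\xi(M)=\frac1M\sum_{|t_{p,j}|>1/M}|t_{p,j}|.
\]
The coefficients $t_{p,j}$ of modulus above $1/M$ contribute at most $4S\eta M^2g_\xi(M)$ to $\E\max_s|\ip\xi{x_s}|$. Let $Y_{k,j}$ be the part of $\ip\xi{W_{k,j}}$ that comes from the other coefficients. For $|t|\le1$ we have $\cosh(t\log M)-1\le Mt^2$, so \eqref{eq:bessel} gives
\[
\E M^{\pm MY_{k,j}}\le\exp\Big(2\eta M^3\sum_pt_{p,j}^2\Big)\le2 .
\]
Hence $\E\max_kM|Y_{k,j}|\le\log(4S)/\log M\le4$, and
\begin{equation}\label{eq:max}
\E\max_s|\ip\xi{x_s}|\le16+8Tg_\xi(M)\log M.
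\end{equation}

For each $p\in\PP$, sum $g_\xi$ over the vectors representing $v_p$ and orthonormal coordinates of $\phi_{p,a}$. Let $g(M)$ be the $\omega$-average of these sums. Summing over all powers of two, $\sum_Mg_\xi(M)\le2\sum t_{p,j}^2$, and so $\sum_Mg(M)=O_{a,\Theta}(1)$. On the other hand, $\sum_M1/\log M$ diverges. Thus $Tg(M)\log M\le1$ for some $M\in[M_1,M_2]$. The lemma follows from \eqref{eq:max} and (5).
\end{proof}

Let $\Omega$ be the event that $\sum\omega_ph_p\le b/4$ and $\sum\omega_ph_p'\le b'/4$. By the choice of $b$ and $b'$, its probability is as close to $1$ as we wish.

\subsection{Bounding the entropy}
Call $p\in\PP$ \emph{exceptional} for $s$ if $|v_p(e_s)|>b$ or $|\phi_{p,a}(e_s)|>b'$. Let $Z_s$ record the class of order $a+\lceil|v_p(e_s)|\rceil$ of $z^{U_s}$ at each exceptional prime, and let $Z=(Z_s)_s$. By (2), (3), (5) and the Cauchy--Schwarz inequality,
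\[
\E H(Z_s)\ll r\,b^L\big(e^{-c'b}+O_a(1/b')\big)^{1/2}
\]
with $c'\gg1$. So we may assume that
\begin{equation}\label{eq:Z}
\E H(Z_s)\le c_0|\GG|/4.
\end{equation}

\begin{lemma}\label{lem:upper}
On $\Omega$ we have $H(F\mid Z)\ll_{b,b'}r\log M$.
\end{lemma}

\begin{proof}
The set $J$ of primes with $h_p\le b$ and $h_p'\le b'$ has $\omega(J)\ge\frac12$. If $p\in J$ is not exceptional for $s$, then $|\phi_{p,a}(U_s+u_s)|\le2b'+O(1)$. By (1), the term $z^{U_s+u_s}$ then lies in one of $O_{b,b'}(1)$ classes of order $a$. For each $p\in J$, record how many nonexceptional terms lie in each class. This record has entropy $O_{b,b'}(r\log M)$, so it suffices to show that together with $Z$ it determines $F$.

Suppose that $(U_s)$ and $(U_s')$ give the same record and the same $Z$. In
\[
F-F'=\sum_s\big(z^{U_s}-z^{U_s'}\big)z^{u_s},
\]
each summand and its conjugate have valuation at least $-h_p-2b$ at a nonexceptional prime, and at least $a-b-h_p$ at an exceptional one. At $p\in J$ the nonexceptional terms can be matched by classes, so $\ord_p(F-F')\ge a-3b=17b$. Since $\sum\omega_p(h_p+2b)\le3b$, Lemma~\ref{lem:deg} gives $F=F'$.
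\end{proof}

\subsection{Producing a relation}
The $U_s$ are independent given $Z$. Therefore the numbers $I_s=I(U_s;F_s\mid Z)$ telescope, with sum $H(F\mid Z)$. By Lemma~\ref{lem:upper}, \eqref{eq:m} and the choice of $T$, there is an index $s=(k,\alpha,\beta)$ with
\[
\E[I_s\mathbf 1_\Omega]\le c_0\eta|\GG|/4.
\]
Let $J=\{p:\sigma_{k,p}=1\}$. The definition of $Z_s$ involves only $U_s$ and $e_s$, which are independent of $J$. Shearer's inequality, \eqref{eq:dense} and \eqref{eq:Z} therefore give
\[
\E H(v_J(U_s)\mid Z)\ge\eta\,\E H(v_\GG(U_s)\mid Z_s)\ge\tfrac34c_0\eta|\GG|.
\]
Conditioning also on $F_s$ lowers this entropy by at most $I_s$, and by at most $O(|J|)$. Since $\eta|\GG|\ge1$, we have $\E[|J|\mathbf 1_{\Omega^c}]\le\sqrt{2\Prob(\Omega^c)}\,\eta|\GG|$. It follows that
\[
\E\sum_{p\in J}H(v_p(U_s)\mid Z,F_s)\ge\tfrac14c_0\eta|\GG|.
\]
Hence there is $p\in\GG$ for which $H(v_p(U_s)\mid Z,F_s)$ has mean at least $c_0/4$ conditionally on $\sigma_{k,p}=1$. We condition on this event from now on.

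Let $(U'_{s'})$ be a conditionally independent copy of $(U_{s'})$ given $\sigma,y,Z$ and $F_s$. By \eqref{eq:fano},
\begin{equation}\label{eq:differ}
\Prob\big(v_p(U_s)\ne v_p(U_s')\big)\ge4\epsilon.
\end{equation}
Let $U^*$ be whichever of $U_s,U_s'$ has the smaller $v_p$, with $U^*=U_s$ in case of a tie. Dividing the identity $F_s=F_s'$ by $z^{U^*+u_s}$ gives
\begin{equation}\label{eq:rel}
\sum_{s'\ge s}\big(z^{x_{s'}-x_s+N_{s'}}-z^{x_{s'}-x_s+N'_{s'}}\big)=0,
\end{equation}
where $N_{s'}=U_{s'}-U^*-e_{s'}+e_s$, and $N'_{s'}$ is defined in the same way with $U'_{s'}$. By (4), (5) and \eqref{eq:bessel}, this is a $B$-relation.

\subsection{The contradiction}
Let $\ell$ and $\chi_\zeta$ be attached to $p$, and put $\|x\|_*=\sup_{|\zeta|\le2}|\ip{\ell(\zeta)}x|$. The $l$-th Taylor coefficient of $\ell$ has norm at most $\Theta3^{-l}$. So (4) and (5) give $\theta\in(0,1)$, depending only on $L,c,\Theta$, such that
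\begin{equation}\label{eq:noise}
\E e^{\theta\|N\|_*}\le2\qquad\text{for each }N\in\{N_{s'},N'_{s'}\}.
\end{equation}
Similarly, by \eqref{eq:bessel}, the quantities $\|W_{k,j}-w_{p,j}\|_*$ and $\|W_{k',j}\|_*$ for $k'\ne k$ have second moment $O_\Theta(\eta)$. Both $M^2\eta$ and $S\eta$ tend to zero as $M\to\infty$. Thus, outside an event of probability $\epsilon/4$, we have for all $j$, $k'\ne k$ and $N$
\[
\|W_{k,j}-w_{p,j}\|_*\le\frac1{2M},\qquad \|W_{k',j}\|_*\le\frac1{20},\qquad \|N\|_*\le\frac M5.
\]
Assume these bounds. Fix a smooth probability density $\varphi$ supported in $(-1,1)$, and replace each monomial $z^X$ in \eqref{eq:rel} by $\int\varphi(t)\chi_{it}(X)\,dt$. The indices $s'=(k',\alpha',\beta')$ are of three kinds.

If $k'\ne k$, then $\Re\ip\ell{x_s}\ge M-2$ on the imaginary axis by (a), while $\|x_{s'}\|_*\le M/5$. These terms contribute at most $2me^{-M/2}<\frac18$ in total.

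If $k'=k$ and $s'>s$, then $\beta'\le\beta$. By (a), $\chi_\zeta(X)=e^{(\alpha'-\alpha)\zeta}G(\zeta)$, where $G$ is holomorphic and $|G|\le e^{\beta'-\beta+1+\|N\|_*}$ on $|\zeta|\le2$. Integration by parts bounds the integral by
\[
O_\theta(1)\,(1+|\alpha'-\alpha|)^{-2/\theta}e^{-|\beta'-\beta|}e^{\|N\|_*}.
\]
By \eqref{eq:noise} and the subadditivity of $x^\theta$, the $\theta$-th moment of the sum of these bounds is
\[
\ll_\theta\sum_{(l,l')\in\Delta\Z^2\setminus\{0\}}(1+|l|)^{-2}e^{-\theta|l'|}.
\]
This tends to zero as $\Delta\to\infty$. So these terms contribute less than $\frac18$ outside an event of probability $\epsilon/4$.

Finally let $s'=s$. By \eqref{eq:differ} and two applications of (b), with probability at least $2\epsilon$ one of the two terms is $\pm1$ and the other has modulus at most $\frac12$.

The whole sum therefore has modulus at least $\frac14$ with probability at least $\epsilon$. This contradicts (c), and proves Theorem~\ref{thm:sieve}. \qed

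\section{Proof of Proposition \ref{prop:lattice}}\label{sec:lattice}

\subsection{Prerequisites on lattices}
A Euclidean lattice is \emph{stable} if it has determinant $1$ and all its sublattices, of any rank, have determinant at least $1$. Every lattice has a canonical filtration by primitive sublattices, whose successive quotients are stable lattices dilated by increasing factors \cite{Gr,RS}. We call these factors the \emph{slopes}. The least slope is the minimum of $\det^{1/\rk}$ over sublattices, and the greatest is its maximum over quotient lattices. We use two theorems.

\begin{theorem}[{\cite[Theorem 1.3]{GGMT}}]\label{thm:pfr}
If $A\subseteq\Z^D$ is finite and $|A+A|\le K|A|$, then some subset of $A$ of size at least $K^{-C}|A|$ has affine dimension at most $C\log K$. Here $C$ is absolute.
\end{theorem}

\begin{theorem}[{\cite[Theorem 6.7]{RS} and \cite{KL}}]\label{thm:cover}
A stable lattice of rank $d$ has covering radius at most $C\sqrt d$, with $C$ absolute.
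\end{theorem}

In the second theorem, \cite{RS} bounds $C$ in terms of the slicing constant, which is bounded by \cite{KL}.

\begin{lemma}\label{lem:gon}
Let $\Gamma$ have rank $d$. There is an absolute constant $C_0$ such that:
\begin{enumerate}[(i)]
\item if all slopes are at least $1$, then $\sum_{u\in\Gamma}e^{-\pi|u-x|^2}\le e^{C_0d}$ for every $x$;
\item if all slopes are at most $1$, then property (5) holds with $c_1=1/C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Poisson summation the sum is largest at $x=0$. Summing along the filtration, we may assume that $\Gamma$ is stable. Its Voronoi cell $\mathcal V$ is symmetric and has volume $1$. Jensen's inequality and Theorem~\ref{thm:cover} give
\[
1=\sum_u\int_{\mathcal V}e^{-\pi|u+y|^2}dy\ge e^{-C_0d}\sum_ue^{-\pi|u|^2}.
\]

(ii) For a positive definite form $P$, let $\Phi(P)$ be the mean of $\min_uP(x-u)$ over $x\in\Gamma_\R/\Gamma$. Let $D_1\ge\dots\ge D_d$ be the slopes of $\Gamma$ with respect to $P$, repeated according to rank. Squared covering radii are subadditive along a filtration, so $\Phi(P)\ll\sum D_j^2$.

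Every quotient of $\Gamma$ has determinant at most $1$ in the original metric. Hence $D_1^2\cdots D_l^2$ is at most the product of the $l$ largest eigenvalues of $P$. This holds first at the steps of the filtration, and then for all $l$ by concavity. By Weyl's majorization lemma, $\sum D_j^2\le\tr P$.

Now maximize $\Phi$ subject to $P\ge\mathrm{Id}$ and $\tr P\le2d$. Let $\mathcal V$ be the Voronoi cell for the maximizer, and let $\Sigma$ be its covariance matrix. The nearest lattice point is unique almost everywhere, so $\Phi$ has gradient $\Sigma$. Moving toward $\mathrm{Id}+d\,x\otimes x$, for a unit vector $x$, shows that
\[
d\ip{\Sigma x}x\le\tr(P\Sigma)=\Phi(P)\ll d.
\]
Since $\mathcal V$ is convex, Borell's lemma turns this variance bound into (5).
\end{proof}

\subsection{Linearizing the classes}
Write $jA$ for the $j$-fold sumset. We first note that
\begin{equation}\label{eq:growth}
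\log|jA|\gg r\log j\qquad\text{for large }j.
\end{equation}
Indeed, reveal the coordinates of a uniform point of $A$ one at a time. By the chain rule there is $c'\gg1$ such that, for $c'r$ of the coordinates, with probability at least $c'$ the conditional law has no atom above $1-c'$. Take $j$ independent points and condition on all their earlier coordinates. By the Kolmogorov--Rogozin inequality, each such coordinate of their sum has conditional entropy $\gg\log j$. This proves \eqref{eq:growth}.

Let $l_0$ be a large constant. Let $d$ be the number of classes of order $a$ at $p$ occupied by the $z^v$, $v\in A$, and let $R'\subseteq\Z^d$ be the lattice of multiplicative relations among these classes. Let $R$ be the largest member of the canonical filtration of $R'$ whose slopes are at most $2^a4^{l_0}$, and put $G_{p,a}=\Z^d/R$. Both $d$ and $\det R$ are $O_a(1)$, so there are $O_a(1)$ possibilities for $(d,R)$. The slopes of $R'/R$ exceed $2^a4^{l_0}$. In particular, $R$ contains every relation of length at most $2\cdot4^{l_0}$.

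Lift $v\in A$ to $\Z^\PP\times\prod_{p,\,a\le r}G_{p,a}$ by adjoining the basis vectors of its classes. Let $\tilde A$ be the lifted set, $\Gamma_0$ the group it generates, and $v,\phi_{p,a}$ the coordinate maps. Then (1) holds on $\Gamma_0$. If $v(u)=0$, every $\phi_{p,a}(u)$ lies in the corresponding lattice $R'/R$. Filtering by the coordinates, starting with $v$, we see that $\Gamma_0$ with the form $\sum_p|x|_p^2$ is a lattice, and that all its sublattices have determinant at least $1$. Moreover, $v$ is injective on $j\tilde A$ for $j\le4^{l_0}$.

In this range $|j\tilde A|=|jA|\le(jL+1)^r$. Hence $|2j\tilde A|\le8^r|j\tilde A|$ for some $j=2^l$ with $l_0\le l<2l_0$. By Theorem~\ref{thm:pfr} and \eqref{eq:growth}, there is $A_1\subseteq j\tilde A$ with
\[
\dim A_1\le Cr,\qquad\log|A_1|\ge C_*r.
\]
Here $C$ is absolute, and $C_*$ is as large as we wish.

\subsection{Choosing the metric}
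Put $\rho=3jL$ and $Q_1(x)=\rho^{-2}\sum_p|x|_p^2$. Then $Q_1\le r$ on $A_1$. Consider the following data:
\begin{itemize}
\item a sublattice $\Gamma$ of the group generated by $A_1-A_1$;
\item a coset $u_1+\Gamma$ with $u_1\in A_1$, and a point $x\in u_1+\Gamma_\R$;
\item a quadratic form $Q\ge Q_1$ on $\Gamma_\R$.
\end{itemize}
Define
\[
\mathcal Z=\sum_{u\in A_1\cap(u_1+\Gamma)}e^{-\pi Q(u-x)},\qquad
\Psi=\log\mathcal Z+\frac{\log\det_Q\Gamma}{\log\rho}-(C_0+1)\rk\Gamma .
\]
We may \emph{reduce} such data as follows. Replace $\Gamma$ by the largest member of its canonical filtration with slopes at most $1$, choose the best coset, and project $x$ orthogonally onto the affine span of that coset. If the rank drops by $d$, then $\log\mathcal Z$ drops by at most $C_0d$, by Lemma~\ref{lem:gon}(i).

Maximize $\Psi$ among data whose slopes are at most $2$. The maximum exists, because $\det_Q\Gamma$ is bounded and $Q\ge Q_1$, which leaves finitely many $\Gamma$ and a compact set of forms.

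Start with the whole group, with $Q=Q_1$ and $x\in A_1$, and reduce. Since $\det_{Q_1}\Gamma\ge\rho^{-\rk\Gamma}$, this gives $\Psi\ge(C_*-O(1))r$ with an absolute implied constant. So the maximum is at least $r$. At the maximizer all slopes are at most $1$, since otherwise reduction would increase $\Psi$ by at least $d(1-\log2/\log\rho)>0$. In particular $\log\mathcal Z\ge r$.

Give $\Gamma$ the metric $Q$, and let $U=u-u_1$, where $u$ has probability $e^{-\pi Q(u-x)}/\mathcal Z$. Property (2) holds because $Q\ge Q_1$, and (5) is Lemma~\ref{lem:gon}(ii). Optimality in $x$ says that
\[
\E e^{2\pi\ip{x'}{u-x}}\le e^{\pi|x'|^2}\qquad(x'\in\Gamma_\R).
\]
Thus $x=\E u$, and the first bound in (4) follows. Adding $|P\,\cdot\,|^2$ to $Q$ keeps the slopes below $2$ and multiplies the determinant by $2^{\rk P/2}$. Optimality in $Q$ therefore gives the second bound in (4).

Every atom of $U$ is at most $1/\mathcal Z$, so $H(U)\ge r$. Discard the primes for which $v_p$ vanishes on $\Gamma$. As $U$ is determined by its bounded coordinates $v_p(U)$, a positive proportion of the primes remain. For each of them $\Gamma/\ker v_p$ has determinant at most $1$, so the form $v_p$ has norm at least $1$. The second bound in (4) with $\rk P=1$, and Jensen's inequality, give $\var v_p(U)\gg1$. The rest of (3) follows from $A_1\subseteq j\tilde A$. \qed

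\section{Proof of Proposition \ref{prop:char}}\label{sec:char}

As $p\to\infty$, the $p$-adic expansions of our monomials become formal power series over $\C$. These may diverge. We show that they are convergent functions of finitely many formal parameters, and then replace the formal curve by a convergent one.

\subsection{Selecting a prime}
Let $J$ consist of the $\lceil c'r\rceil$ largest primes of $\PP$, where $c'$ is a small constant. Then $\omega(J)\ge c'$. By Lemma~\ref{lem:deg}, there is $a_1=O(1)$ such that the classes of order $a_1$ of $z^U$ at the primes of $J$ determine $U$. The classes of order $1$ at these primes have total entropy at most $r/2$, whereas $H(U)\ge r$. So at least $4\delta_0r$ primes, with $\delta_0\gg1$, satisfy
\begin{equation}\label{eq:nondeg}
H\big(\text{class of order }a_1\text{ of }z^U\ \big|\ \text{class of order }1\text{ of }z^U\big)\ge\tfrac14.
\end{equation}

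Next let $m=8^l$ with $l\ge1$ and $2m\le\prod p$. Take independent copies $U_s,V_s$ of $U$ for $1\le s\le m$, and put
\[
F=\sum_sz^{U_s+V_s},\qquad Y=(F,V_1,\dots,V_m).
\]
By Lemma~\ref{lem:deg}, $F$ is determined by the number of terms in each class of a suitable bounded order, at all primes. Thus $H(F)\ll r\log m$. By independence and symmetry, $I(U_1;Y)\ll r(\log m)/m$. By \eqref{eq:info}, all but $2^{-l}\delta_0r$ primes satisfy
\begin{equation}\label{eq:blind}
\E\big|\E(v_p(\mathring U_1)\mid Y)\big|^2\ll l\,4^{-l}.
\end{equation}
Hence at least $2\delta_0r$ primes exceed $\sqrt r$ and satisfy \eqref{eq:nondeg} and all the inequalities \eqref{eq:blind}. Call them \emph{candidates}.

Call a prime \emph{$(\Theta,B)$-good} if it has the property in Proposition~\ref{prop:char}. It suffices to prove the following claim.

\smallskip
\emph{If one candidate is chosen in each member of the sequence, then there is $\Theta$ such that, for every $B$, the chosen prime is almost always $(\Theta,B)$-good.}
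\smallskip

Indeed, suppose that the proposition fails. Then for each integer $\Theta\ge1$ there is $B_\Theta$ such that, almost always, fewer than $2^{-\Theta}\delta_0r$ primes are $(\Theta,B_\Theta)$-good. In each member, choose a candidate lying outside all those sets of good primes that obey this bound. This choice contradicts the claim.

\subsection{Passing to the limit}
Fix a choice of candidates, and drop $p$ from the notation. For each $a$, the group $G_a$ is almost always the same.

Let $\mathcal O$ be the ultraproduct of the rings $\Z_p$. Then $\varprojlim\mathcal O/p^a\mathcal O$ is a complete discrete valuation ring. Since $p\to\infty$, its residue field has characteristic zero, and it has the cardinality of the continuum. By Cohen's structure theorem the ring embeds in $\C[[t]]$, with $p\mapsto t$. Property (1) then gives homomorphisms $G_a\to\C((t))^\times/(1+t^a\C[[t]])$. Writing a Laurent series as
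\[
\kappa\,t^{v}\exp\Big(\sum_{l\ge1}\lambda_lt^l\Big),
\]
we obtain homomorphisms $v:G_1\to\Z$, $\kappa:G_1\to\C^\times$ and $\lambda_l:G_{l+1}\to\C$.

Let $\mathcal F=\bigoplus_a\operatorname{Hom}(G_a,\R)$. An element $\xi\in\mathcal F$ almost always defines a linear form on $\Gamma_\R$, and hence a vector, with $|\ip\xi x|\ll_\xi|x|_p$. The limiting inner product on $\mathcal F$ gives, after factoring out null vectors and completing, a real Hilbert space $\HH$. It contains $\log|\kappa|$ and $v$, and $v\ne0$ by (3) and (4). Put $\lambda(t)=\sum\lambda_lt^l\in\HH_\C[[t]]$.

Finite tuples of $B$-tame vectors, or of copies of $U$, have tight images in $\prod_aG_a$. They therefore have a limit in law, which we denote by the same letters. For a tame $X$ the map $\xi\mapsto\ip\xi X$ extends to a bounded operator $\HH_\C\to L^2$. The same holds for $\mathring U$, and (4) remains true in $\HH$.

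Suppose that $\sum_s\pm z^{X_s}=0$ holds along the sequence. Each value of the first $a$ coordinates of the tuple that has positive limiting probability is almost always attained by an actual relation. Letting $a\to\infty$, we get almost surely
\begin{equation}\label{eq:formal}
\sum_s\pm\kappa(X_s)\,t^{v(X_s)}e^{\ip{\lambda(t)}{X_s}}=0\qquad\text{in }\C((t)).
\end{equation}

Let $U,U'$ be independent. By \eqref{eq:nondeg}, with positive limiting probability we have $v(U-U')=0$ and $\lambda_l(U-U')\ne0$ for some $l<a_1$. So some $\lambda_l$ lies outside $\C v$, and we can fix $w\in\HH$ with
\begin{equation}\label{eq:w}
\ip vw=0,\qquad\ip{\lambda(t)}w\ne0.
\end{equation}

\subsection{Finitely many parameters}
Let $\nu$ be the least value that $v(U)$ takes with positive limiting probability, and call this probability $\pi_0$. With $m$ and $Y$ as above, let $(U_s')$ be a conditionally independent copy of $(U_s)$ given $Y$. Then
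\begin{equation}\label{eq:UV}
\sum_{s=1}^m\big(z^{U_s+V_s}-z^{U_s'+V_s}\big)=0.
\end{equation}
Each $U_s$ and each $U_s'$ is independent of $V_1$.

We claim that for large $m$ the event
\[
\mathcal E=\{v(V_1)=v(U_1)=\nu\ne v(U_1')\}
\]
has positive limiting probability. Put $\theta=\Prob(v(U_1)=\nu\mid Y)$. Then $\Prob(\mathcal E)=\E[\mathbf 1_{v(V_1)=\nu}\,\theta(1-\theta)]$, while $\E[\mathbf 1_{v(V_1)=\nu}\,\theta]\to\pi_0^2$. If $\Prob(\mathcal E)\to0$, then $\theta=1-o(1)$ with probability at least $\pi_0^2-o(1)$, and on that event $\E(v(U_1)\mid Y)=\nu+o(1)$. But $\lim\E v(U)>\nu$, because $\var v(U)\gg1$. This contradicts \eqref{eq:blind} for large $m$. Fix such an $m$.

In the limit, for $\tau\in\C$ and $\xi\in\HH_\C$, put
\[
R(\tau,\xi)=\sum_X\pm\kappa(X)\,\tau^{v(X)-2\nu}e^{\ip\xi{X-2\E U}}\in L^2,
\]
where $X$ runs over the $2m$ exponents in \eqref{eq:UV}, with their signs. By (4), $R$ is an entire map into $L^2$. By \eqref{eq:formal}, $R(t,\lambda(t))=0$ as a formal series.

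\begin{lemma}\label{lem:fred}
The operator $D=\partial_\xi R(0,0)$ is bounded below on the orthogonal complement of a finite-dimensional subspace $\mathcal T\subseteq\HH_\C$.
\end{lemma}

\begin{proof}
We have
\[
D\xi=\sum_s\Big(c_s\ip\xi{\mathring U_s}-c_s'\ip\xi{\mathring U_s'}+(c_s-c_s')\ip\xi{\mathring V_s}\Big),
\]
where $c_s,c_s'$ are bounded random variables, and $c_1\ne0=c_1'$ on $\mathcal E$. If the lemma fails, there is an orthonormal sequence $\xi_l$ with $D\xi_l\to0$ in $L^2$. Multiply $D\xi_l$ by $\overline{\ip{\xi_l}{\mathring V_1}}$ and average over $l\le N$.

If $X$ is a copy of $U$ independent of $V_1$, then conditioning on $X$ and using (4) gives
\[
\E\Big|\sum_{l\le N}\ip{\xi_l}{\mathring X}\overline{\ip{\xi_l}{\mathring V_1}}\Big|^2\ll N.
\]
So all terms but one disappear as $N\to\infty$, and
\[
(c_1-c_1')\,\frac1N\sum_{l\le N}|\ip{\xi_l}{\mathring V_1}|^2\to0\qquad\text{in }L^1.
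\]
The quadratic form $\sum_{l\le N}|\ip{\xi_l}\cdot|^2$ on $\HH$ has trace $N$, rank at most $2N$ and norm at most $1$. It therefore has at least $N/2$ eigenvalues that are at least $\frac14$. By the second bound in (4), the last average exceeds a positive constant with probability tending to $1$. This contradicts $\Prob(\mathcal E)>0$.
\end{proof}

Let $D^+:L^2\to\mathcal T^\perp$ be a bounded left inverse of $D|_{\mathcal T^\perp}$. By the holomorphic implicit function theorem, the solutions of $D^+R(\tau,\xi)=0$ near the origin have the form $\xi=\Xi(\tau,y)$, where $y$ is the projection of $\xi$ to $\mathcal T$ and $\Xi$ is holomorphic. The same holds for formal solutions, whose coefficients are determined recursively. Thus $\lambda(t)=\Xi(t,y(t))$ for a formal curve $y(t)$ in $\mathcal T$.

\subsection{A convergent curve}
Let $\mathfrak p$ be the prime ideal of convergent power series in $(\tau,y)$ that vanish on $(t,y(t))$. By \eqref{eq:w}, it does not contain $\tau\ip\Xi w$. By R\"uckert's Nullstellensatz and the curve selection lemma, there is a holomorphic arc $(\tau(z),y^*(z))$ with value $0$ at $z=0$, on which $\mathfrak p$ vanishes but $\tau\ip\Xi w$ does not vanish identically. For small $z\ne0$ define, locally,
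\[
\ell(z)=\log|\kappa|+v\log\tau(z)+\Xi(\tau(z),y^*(z)),\qquad\psi=\kappa/|\kappa|.
\]

Consider the limit of any sequence of $B$-relations. By Cauchy's estimates, the power series $\ip{\Xi(\tau,y)}{X_s}$ converge almost surely on a fixed polydisc, which does not depend on $B$ or on the relation. By \eqref{eq:formal}, the function
\[
\sum_s\pm\kappa(X_s)\,\tau^{v(X_s)}e^{\ip{\Xi(\tau,y)}{X_s}},
\]
multiplied by a power of $\tau$, lies in $\mathfrak p$ almost surely. Hence, on a fixed punctured disc,
\begin{equation}\label{eq:exact}
\sum_s\pm\psi(X_s)e^{\ip{\ell(z)}{X_s}}=0.
\end{equation}

There are arbitrarily small $z_0$ with $\ell'(z_0)\notin\C\cdot\Re\ell(z_0)$. Otherwise the function $\ip{\ell'}w/\ip{\ell'}v$, which is holomorphic near $0$ and vanishes there, would be real, and hence identically zero. Then $\ip\Xi w$ would vanish on the arc.

Near such a point, $\ell=v\log|\tau(z_0)|+O(1)$, with a bound independent of $z_0$. We take $z_0$ so small that $\Re\ell(z_0)\ne0$ and that, by (4) and Cauchy's estimates, this formula implies (b). Since $\mathcal F$ is dense in $\HH$, we can choose $w_1,w_2\in\mathcal F$ with
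\[
\ip{\Re\ell(z_0)}{w_1}=0,\qquad\ip{\ell'(z_0)}{w_1}\ne0,\qquad\ip{\Re\ell(z_0)}{w_2}=3.
\]
Use $\zeta=\ip{\ell(z)-\ell(z_0)}{w_1}$ as a local coordinate. After multiplying $w_1$ by a large constant, the disc $|\zeta|<4$ corresponds to a small neighbourhood of $z_0$, on which $\Re\ip\ell{w_2}\ge2$. This gives (a) in $\HH$. All the choices so far are independent of $B$, and they determine $\Theta$.

It remains to return to the sequence. Given $B$, approximate $\ell$ to within $\epsilon'$ on $|\zeta|\le3$ by a polynomial in $\zeta$ with coefficients in $\mathcal F\otimes\C$. This almost always defines a map into $\Gamma_\C$. Add to it $w_1$ times a scalar polynomial of size $O(\epsilon')$, so as to restore the identity in (a). Call the result $\tilde\ell$. For small $\epsilon'$ it almost always satisfies (a) and (b).

For the limit of any sequence of $B$-relations, the suprema over $|\zeta|\le2$ of $|\ip\ell{X_s}|$ and of $|\ip{\tilde\ell-\ell}{X_s}|/\epsilon'$ are bounded in $L^2$, uniformly in the relations and in $\epsilon'$. So if $\epsilon'$ is small in terms of $B$, then \eqref{eq:exact} shows that this sequence almost always satisfies (c) for $\tilde\ell$. As the sequence was arbitrary, (c) holds almost always for all $B$-relations at once. This proves the claim. \qed

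\section{Proof of Theorem \ref{thm:corr}}\label{sec:corr}

We may assume that $n=\prod p^{e_p}$ is a product of powers of $r$ split primes. Every $\lambda\in\Lambda_n$ is congruent to $1$ modulo $1+i$, so no sum of odd length vanishes. Call a tuple with sum zero \emph{irreducible} if no nonempty proper subsum vanishes. There are none of length $4$, since two distinct circles meet in at most two points. It suffices to prove that for each $k\ge3$ the number $T$ of irreducible $2k$-tuples is $O(\N^{k-\delta})$ for some $\delta>0$.

Let $k$ be the least integer for which this fails. Take a sequence of $n$ with $\N\to\infty$ and $T\ge\N^{k-o(1)}$, and let $X=(X_1,\dots,X_{2k})$ be a uniformly random irreducible tuple. We say \emph{typically} to mean with probability $1-o(1)$.

\subsection{Short subtuples}

\begin{lemma}\label{lem:typ}
Let $j<k$ and $c>0$. If $B\subseteq\Lambda_n^j$ and $|B|\le\N^{j-c}$, then typically $(X_1,\dots,X_j)\notin B$.
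\end{lemma}

\begin{proof}
Remove from $B$ the tuples with a vanishing subsum, and let $F_B(x)=\sum_{Y\in B}e(\ip{Y_1+\dots+Y_j}x)$. By the minimality of $k$, $\|F_B\|_2^2\le j!\,|B|+O(\N^{j-\delta})$. By Theorem~\ref{thm:Lq}, the number of tuples in $S_{2k}(n)$ that begin with an element of $B$ is at most
\[
\|F_B\|_2\,\big\|(\N r_n)^{2k-j}\big\|_2\ll\N^{k-c'}
\]
for some $c'>0$.
\end{proof}

For a set $\mathcal Q$ of prime factors of $n$, put $w(\mathcal Q)=\sum_{p\in\mathcal Q}\log(e_p+1)$. At each prime the least valuation in $X$ occurs twice. So some two entries have equal valuations on a subset of $\mathcal Q$ of weight at least $w(\mathcal Q)/(2k^2)$. There are at most $2^{|\mathcal Q|}e^{-w(\mathcal Q)/(2k^2)}\N^2$ such pairs. Lemma~\ref{lem:typ} therefore gives, uniformly in $\mathcal Q$,
\begin{equation}\label{eq:weight}
w(\mathcal Q)\le2k^2|\mathcal Q|+o(\log\N).
\end{equation}
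In particular $r\asymp\log\N$, and in any set of $\gg r$ primes at least half have $e_p=O(1)$. Chernoff's bound and Lemma~\ref{lem:typ} now give the following.

\begin{itemize}
\item[$(*)$] Fix a set of $\gg r$ primes and a partition of $\{1,\dots,k-1\}$ into at most two parts. Typically, the valuations of $X_1,\dots,X_{k-1}$ induce this partition at $\gg r$ of these primes.
\end{itemize}

\subsection{Resonances}
The next lemma is a larger sieve argument. Related residue class bounds appear in \cite{XZ}.

\begin{lemma}\label{lem:cube}
For $c>0$ there is $\eta>0$ with the following property. Let $\mathcal Q$ be a subset of the $\eta r$ smallest prime factors of $n$, and prescribe one class of order $1$ at each $p\mid n$. Then any set $\{\lambda z^v:v\in\{0,1,2\}^{\mathcal Q}\}$ has $O_c(1)$ elements that lie in at least $cr$ of the prescribed classes.
\end{lemma}

\begin{proof}
Among sufficiently many such elements, two share at least $c^2r/2$ classes. Let $u\ne1$ be their ratio, and let $P$ be the largest of the $\eta r$ smallest primes. The Gaussian integer $(u-1)\prod_{p\in\mathcal Q}p^2$ has norm at most $4P^{4\eta r}$. This norm is divisible by $(c^2/2-\eta)r$ primes larger than $P$, which is impossible for small $\eta$.
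\end{proof}

Call a tuple \emph{resonant} at $p$ if its entries have equal valuation and their sum has larger valuation. In that case the class of order $1$ of the first entry is determined by the other entries. At each of the $\eta r$ smallest primes, divide the range of exponents into blocks of two or three consecutive values. Lemma~\ref{lem:cube} then shows that for some $c'>0$
\begin{equation}\label{eq:res}
\#\{Y\in\Lambda_n^j: Y\text{ is resonant at }cr\text{ or more primes}\}\le\N^{j-c'}.
\end{equation}

Call a tuple \emph{balanced} at $p$ if its valuations are all equal or take two values equally often. Suppose that $X$ is not balanced at $p$. Then fewer than $k$ entries of $X$, or of $\bar X$, have the least valuation, and these form a resonant subtuple. By \eqref{eq:res} and Lemma~\ref{lem:typ}, $X$ is typically balanced at all but $o(r)$ primes. We call such tuples \emph{almost balanced}.

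\subsection{Halving the tuple}
By $(*)$, $X$ is typically balanced with two distinct valuations at $\gg r$ primes. At each of these, the $k$ entries of smaller valuation are resonant. By symmetry, with probability $\gg1$ the tuple $Y=(X_1,\dots,X_k)$ is resonant at $cr$ primes, for a fixed $c>0$. The set $B$ of such $Y$ has $|B|\le\N^{k-c'}$ by \eqref{eq:res}.

Let $R(\xi)$ be the set of $k$-tuples with sum $\xi$ and no vanishing subsum. Each irreducible tuple has the form $(Y,-Y')$ with $Y,Y'\in R(\xi)$. Call $\xi$ \emph{rich} if $|R(\xi)|>\N^{c'/2}$. Only $o(T)$ pairs have $Y\in B$ and $\xi$ not rich.

Among the pairs with $\xi$ rich, the proportion in which $Y'$ is a permutation of $Y$ is $o(1)$. The other reducible pairs number $O(\N^{k-\delta})=o(T)$. So there are $\asymp T$ pairs with $\xi$ rich, and all but $o(T)$ of them give almost balanced irreducible tuples.

Choose a rich $\xi$ with probability proportional to $|R(\xi)|^2$, and then choose $Y,Y',Y''$ independently in $R(\xi)$. Typically all three pairs give almost balanced tuples. At a prime where all three are balanced, $Y$ is itself balanced. Indeed, if $Y$ takes two valuations with multiplicities $l$ and $k-l$, then both $Y'$ and $Y''$ take them with multiplicities $k-l$ and $l$, which forces $l=k/2$. We conclude that
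\begin{equation}\label{eq:half}
\Prob\big((X_1,\dots,X_k)\text{ lies in }B\text{ and is almost balanced}\big)\gg1.
\end{equation}

By $(*)$, there are typically $\gg r$ primes at which $X_2,\dots,X_{k-1}$ have a common valuation different from that of $X_1$. If $k=3$ or $k\ge5$, then $(X_1,\dots,X_k)$ is not balanced at these primes, contrary to \eqref{eq:half}.

Let $k=4$, and take $\eta$ from Lemma~\ref{lem:cube} for the constant $c/2$. Typically $(X_2,X_3)$ is resonant at $o(r)$ primes, and has equal valuations at $\gg r$ of the $\eta r$ smallest primes. We count the almost balanced $Y\in B$ for which $(Y_2,Y_3)$ has these two properties.

Fix $Y_2$ and $Y_3$. Fix also the $o(r)$ unbalanced primes, the valuations of $Y_1$ and $Y_4$ there, and their unit factors. By \eqref{eq:weight}, these last choices number $\N^{o(1)}$. Now $Y_1$ determines $Y_4$. Let $\mathcal Q$ be the set of balanced primes, among the $\eta r$ smallest, at which $Y_2$ and $Y_3$ have equal valuations. There $Y_1$ and $Y_4$ also have equal valuations, so $Y_4/Y_1$ stays constant as the exponents of $Y_1$ at $\mathcal Q$ vary.

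At a prime where $Y$ is resonant and $(Y_2,Y_3)$ is not, the numbers $Y_1(1+Y_4/Y_1)$ and $-(Y_2+Y_3)$ have the same class of order $1$. This prescribes the class of $Y_1$. By Lemma~\ref{lem:cube}, the count is at most $\N^{3+o(1)}2^{-c''r}$ for some $c''>0$. Together with \eqref{eq:half}, this contradicts Lemma~\ref{lem:typ} for $j=3$. \qed

\end{document}
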